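\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\bN}{\bar{\mathcal N}}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}

\begin{document}
\begin{center}
{\bf THE NASH PROBLEM ON ARCS IN MIXED CHARACTERISTIC\\
AND THE CODIMENSION OF DIVISORIAL FAMILIES OF ARCS}
\end{center}
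\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\small{\sc Abstract.} Let $(X,O)$ be a normal surface singularity with algebraically closed residue field, whose local ring need not contain a field. We define the space $\cH$ of arcs through $O$, extending the definition of Nash to mixed characteristic. Each divisorial valuation $v$ centred at $O$ gives a closed irreducible set $\bN_v\subset\cH$.
\begin{itemize}
\item The Nash map is bijective for every normal surface singularity of mixed characteristic.
\item In equal or mixed characteristic, the codimension of $\bN_v$ in $\cH$ is the log discrepancy of $v$ over the minimal resolution, minus one.
\item These results rest on a numerical criterion for $\bN_v\not\subset\bN_{v'}$, which contains the criterion of Morales and is valid in every dimension.
\item In every characteristic $p>0$ there are pairs of divisors with the same combinatorial type but different inclusion relations. So no criterion depending only on the intersection matrix can be necessary and sufficient.
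\end{itemize}}

\section{Introduction}

Let $(X,O)$ be a normal surface singularity over an algebraically closed field $k$, let $\pi:\tilde X\to X$ be its minimal resolution, and let $E_i$ be the exceptional curves. The space of arcs through $O$ is the union of irreducible closed sets $\bN_{E_i}$. Nash \cite{N} asked whether each of them is an irreducible component.

Pl\'enat \cite{P} separated these sets by orders of functions, and this led to numerical criteria \cite{PP,Mo}. Morales \cite{Mo} proves $\bN_{E_i}\not\subset\bN_{E_j}$ when there is a positive cycle $\Delta=\sum n_hE_h$ with
\begin{equation}\label{mor}
n_i<n_j\qquad\text{and}\qquad \Delta\cdot E_h\le-2K_{\tilde X}\cdot E_h\quad\text{for all }h,
\end{equation}
and he studies the intersection matrices for which this happens for all $i\neq j$. In characteristic zero the problem was solved by Fern\'andez de Bobadilla and Pe Pereira \cite{FP}. De Fernex and Docampo \cite{dFD1} extended the solution to divisors on minimal models in any dimension. For positive characteristic see de Fernex and Wang \cite{dFW}, who treat rational double points and review the earlier cases.

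A finer question is to find the dimension of the local ring of the arc space at the generic point $\alpha_v$ of $\bN_v$, for any divisorial valuation $v$. The completion of this ring is Noetherian \cite{R}, and its dimension lies between the Mather--Jacobian and the Mather log discrepancies of $v$ \cite{MR,dFD2}.

All these works use a ground field, although the minimal resolution and its intersection matrix exist without one \cite{Li}. We take an \emph{arc} to be a local homomorphism from $\cO_{X,O}$ to a complete discrete valuation ring $V$ with perfect residue field and a chosen uniformizer. In contrast with Greenberg schemes, the ring $V$ varies with the arc, and so does the order of $p$. These arcs form a scheme $\cH$, constructed in Section 2. Over a field it has the same underlying space as the scheme of Nash.

Write $\ld(v)$ for the log discrepancy of $v$ with respect to $\tilde X$. In particular $\ld(\ord_{E_i})=1$.

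\begin{definition}
Two distinct divisorial valuations $v,v'$ centred at $O$ satisfy the numerical condition $(NN_{(v,v')})$ if there is an effective exceptional $\Q$-divisor $\Delta$ on $\tilde X$ with
\[
\ld(v)+v(\Delta)<\ld(v')+v'(\Delta)+1\qquad\text{and}\qquad
\Delta\cdot E_h\le K_{\tilde X}\cdot E_h\quad\text{for all }h.
\]
\end{definition}

We have $K_{\tilde X}\cdot E_h\ge0$. So for $v=\ord_{E_i}$ and $v'=\ord_{E_j}$ every solution of (\ref{mor}) can be used, and now $\Delta=0$ can be used too.

\begin{theorem}\label{T1}
Let $(X,O)$ be the spectrum of a complete normal local ring of dimension two, not regular, of equal or mixed characteristic, with algebraically closed residue field.
\begin{enumerate}
\item If $(NN_{(v,v')})$ holds, then $\bN_v\not\subset\bN_{v'}$.
\item The irreducible components of $\cH$ are the sets $\bN_{E_i}$, and these are distinct. That is, the Nash map is bijective.
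\item For every divisorial valuation $v$ centred at $O$, $\dim\cO_{\cH,\alpha_v}=\ld(v)-1$.
\end{enumerate}
\end{theorem}

Perfect residue fields, and hence singular points of arithmetic surfaces, are covered by Remark \ref{perf}.

The proof works in any dimension and does not use resolution of singularities. From now on $k$ is algebraically closed and we are in one of two cases:
\begin{itemize}
\item[(E)] $\Lambda=k$, $P_0=k[x_1,\dots,x_n]$ and $l=0$;
\item[(M)] $k$ has characteristic $p>0$, $\Lambda=W(k)$ is its ring of Witt vectors, and
\[
P_0=\Lambda[[x_1,\dots,x_l]][x_{l+1},\dots,x_{n-1}].
\]
\end{itemize}
Put $\A=\Spec P_0$. The letters $X,Y,Z$ denote integral separated schemes of finite type and generically \'etale over $\A$. Let $X^0=X$ in case (E), and let $X^0$ be the zero set of $p,x_1,\dots,x_l$ in case (M). Arcs will have their centre in $X^0$. This setting contains all affine varieties over $k$ and all affine integral flat $W(k)$-schemes of finite type. By Cohen's theorem it also contains the spectra of complete local domains of mixed characteristic with residue field $k$. For these, $l=n-1$ and $X^0$ is the closed point.

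For $Z$ normal we use the canonical divisor $K_Z$ defined on the regular locus by the Jacobian determinant of $Z\to\A$. A \emph{divisorial valuation} over $X$ is $v=q\ord_E$, where $q\ge1$ is an integer and $E$ is a prime divisor on a normal $Z$ with a birational morphism to $X$. Let $Y\to X$ be proper and birational, with $Y$ normal and $K_Y$ $\Q$-Cartier. We put
\[
\ld_Y(v)=q(1+\ord_EK_Z)-v(K_Y),
\]
and call $Y$ \emph{canonical} if $\ld_Y(v)\ge1$ for all $v$.

\begin{theorem}\label{T2}
Let $X$ be affine, let $\Sigma\subset X^0$ be closed, and let $\cH$ be the space of arcs centred in $\Sigma$. Put $\varepsilon=0$ if $\Sigma=X$ and $\varepsilon=1$ otherwise. Let $\pi:Y\to X$ be projective and birational with $Y$ canonical. Let $v,v'$ be divisorial valuations centred in $\Sigma$.
\begin{enumerate}
\item Let $\Delta\ge0$ be a $\Q$-Cartier $\Q$-divisor on $Y$ with $K_Y-\Delta$ nef over $X$. If $v\ne v'$ and $\bN_v\subset\bN_{v'}$, then
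\[
\ld_Y(v)+v(\Delta)\ge\ld_Y(v')+v'(\Delta)+1.
\]
\item If $K_Y$ is nef over $X$, then $\dim\cO_{\cH,\alpha_v}\le\ld_Y(v)-\varepsilon$. Equality holds if the centre of $v$ is a regular point of $Y$ lying on a component of $\pi^{-1}(\Sigma)$ of codimension $\varepsilon$.
\item In case {\rm(E)} with $\Sigma=X$, part 2 also holds for the completion of $\cO_{X_\infty,\alpha_v}$.
\end{enumerate}
\end{theorem}

In particular, for $\Sigma\neq X$, every divisor over $\Sigma$ on a minimal model gives an irreducible component of $\cH$. For varieties of characteristic zero this is the theorem of \cite{dFD1}.

One would like a numerical condition equivalent to $\bN_v\subset\bN_{v'}$. For two divisors over the origin of $\mathbb C^2$, the inclusion depends only on the combinatorial type of the sequence of blow-ups which produces them \cite{FPP}. This fails in every positive characteristic.

\begin{theorem}\label{T3}
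Let $k$ have characteristic $p>0$. There are prime divisors $E'$ and $E_\mu$, $\mu\in k$, over the origin of $\A^2_k$ such that all pairs $(E_\mu,E')$ have the same combinatorial type, while $\bN_{E_\mu}\subset\bN_{E'}$ if and only if $\mu=0$.
\end{theorem}

Section 2 extends to our arcs the change of variables formula of Denef and Loeser \cite{DL}, in the form given in \cite{dFD2}. Section 3 attaches weights to arcs, combining the codimension formula of \cite{ELM} with the weight of a pluricanonical form (compare \cite{MN}). Section 4 is the main step. As in Lejeune-Jalabert's approach \cite{LJ} we study a wedge, and as in Drinfeld's paper \cite{Dr} we reduce it modulo a Weierstrass polynomial. The ramification estimate of \cite{dFD1} needs tameness, so we count parameters at all the roots of that polynomial instead. In case (M) the roots are described by the theory of Fargues and Fontaine \cite{FF}. Section 5 proves Theorems \ref{T1} and \ref{T2}, and Section 6 contains the examples.

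\section{Arcs, jets, change of variables}

\subsection{The space of arcs}

In case (M), a \emph{disc} over a perfect $k$-algebra $R$ is a quotient
\[
V=W(R)[[t]]/(f),\qquad f\equiv p\pmod t.
\]
Since $p$ is a nonzerodivisor in $W(R)$, the element $t$ is a nonzerodivisor in $V$, the ring $V$ is $t$-adically complete, and $V/tV=R$. So every element of $V$ is uniquely a series $\sum[b_i]t^i$ with Teichm\"uller coefficients. In particular $p=\sum_{i\ge1}[a_i]t^i$ in $V$, and $p-\sum[a_i]t^i$ generates $(f)$. Thus discs correspond to sequences $(a_i)_{i\ge1}$ in $R$. The zero sequence gives $R[[t]]$. In case (E), the only disc over a $k$-algebra $R$ is $R[[t]]$.

Let $X$ be affine. An \emph{arc} on $X$ over $R$ is a disc $V$ with a $\Lambda$-homomorphism $\cO(X)\to V$ sending $x_1,\dots,x_l$ into $tV$. Choose generators $y$ of the $P_0$-algebra $\cO(X)$. The \emph{coordinates} of the arc are the $a_i$ and the coefficients of the images of $x$ and $y$. Its \emph{$N$-jet} is its reduction modulo $t^N$, which is given by the coordinates of index $<N$.

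Evaluate an equation of $X$ on universal coordinates. In case (M) the coefficient of $t^i$ is a polynomial in $p$-power roots of the coordinates of index $\le i$. Hence $N$-jets are parametrized by the perfection $X_N$ of a $k$-scheme of finite type, and arcs by $X_\infty=\varprojlim X_N$. The space underlying $X_1$ is $X^0$. These schemes glue when $X$ is not affine. In case (E) they are the usual jet and arc schemes.

We represent a point $\gamma\in X_\infty$ by an arc over an algebraically closed field $L$. Then $V$ is a complete discrete valuation ring, and it defines an order function $\ord_\gamma$. Let $x\gamma$ be the image of $\gamma$ in $\A_\infty$. Let $d_N(\gamma)$ be the transcendence degree over $k$ of the coordinates of index $<N$. We call $\gamma$ \emph{fat} if $\cO(X)\to V$ is injective. A generization of a fat arc is fat.

Suppose that $V$ is obtained from a disc $V'$ over an algebraically closed subfield of $L$. Every finite extension of $\Frac V'$ is totally ramified, so
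\begin{equation}\label{alg}
\Frac V'\text{ is algebraically closed in }\Frac V.
\end{equation}
It follows that the coordinates of a fat arc $\gamma$ are algebraic over those of $x\gamma$. Thus $\gamma$ is a closed point of its fibre over $\A_\infty$, and we get:
\begin{equation}\label{fib}
\text{if $\beta$ is a generization of a fat arc $\alpha$ and $x\beta=x\alpha$, then $\beta=\alpha$.}
\end{equation}

\subsection{Linearization}\label{lin}

We write this subsection for case (M), with coefficient rings general enough for Section 4. In case (E), take $B=L$ and delete $\xi,f,b,g$.

Let $Z$ be regular at a point $\zeta$. Near $\zeta$ it is defined in $\Spec P$, where $P=P_0[y_1,\dots,y_r]$, by equations $F=(F_1,\dots,F_r)$ which are part of a regular system of parameters. The divisor $K_Z$ is defined by $\det F_y$, where $F_y=\partial F/\partial y$. Put $z=(x,y)$.

Let $B$ be a complete discrete valuation ring over $\Lambda$, with uniformizer $\xi$ and algebraically closed residue field $L$. We assume either that $B=W(L)$ and $\xi=p$, or that $L$ has characteristic zero. Let $\sigma:P\to B$ be a $\Lambda$-homomorphism whose reduction is an $L$-point with image $\zeta$. For a tuple $\tilde z$ in $B[[t]]$ congruent to $\sigma(z)$ modulo $(\xi,t)$, and for $G\in P$, put
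\begin{equation}\label{tay}
G(\tilde z)=\sum_I\sigma(\partial^{[I]}G)\,(\tilde z-\sigma(z))^I,
\end{equation}
where the $\partial^{[I]}$ are the Hasse derivatives. This is a ring homomorphism in $G$, and it obeys Taylor's formula in $\tilde z$.

An arc over $B$ is given by a pair $(f,\tilde z)$ with $f\equiv\xi\pmod t$ and $F(\tilde z)\equiv0\pmod f$. Only the ideal $(f)$ and the class of $\tilde z$ modulo $f$ matter. Its $N$-jet consists of the ideal $(f,t^N)$ and the class of $\tilde z$ modulo this ideal. When $B=W(L)$, $\zeta\in Z^0$ and $\sigma(z)$ is a Teichm\"uller lift, these are the arcs and jets already defined.

Let $B'\subset B$ be a subring of the same kind containing $\xi$ and $\sigma(P)$. A jet is \emph{defined over $B'$} if it is represented by a pair with entries in $B'[[t]]$. We will be given a family of such subrings with an operation called \emph{adjoining a parameter}. It enlarges $B'$ so that its residue field contains one prescribed element of $L$. In this section the subrings are the $W(L')$, and the operation replaces $L'$ by the algebraic closure of a simple extension of $L'$.

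Suppose that $F(\tilde z)=fg+t^NH$ with $N\ge1$. Taylor's formula gives
\begin{equation}\label{newton}
F(\tilde z+t^Nu)\equiv(f+t^Nb)\,g+t^N\bigl(H+M(b,u)\bigr)\pmod{t^{2N}},
\end{equation}
where $M(b,u)=-bg+F_z(\tilde z)u$. The matrix $M$ has $r$ rows and $n+r$ columns.

\begin{lemma}\label{rank}
The matrix $M$ has rank $r$ modulo $(\xi,t)$.
\end{lemma}

\begin{proof}
In case (E) this is the Jacobian criterion. In case (M), suppose first that $L$ has characteristic zero. The ring $P[1/p]$ is Jacobson, and its residue fields at maximal ideals are finite over $\Lambda[1/p]$. The Jacobian criterion shows that $F_z$ has rank $r$ at the closed points of a neighbourhood of $\zeta$ in $Z[1/p]$, and hence at $\zeta$.

Now let $B=W(L)$. Choose a flat local extension $P_\zeta\to P'$ such that $P'$ is complete, has residue field $L$, and has maximal ideal $\fm'=\fm_\zeta P'$. There is a canonical map $W(L)\to P'$. The map $G\mapsto G-G(\tilde z(0))$ is a $\Lambda$-derivation $P\to\fm'/\fm'^2$. Since $z$ is a $p$-basis of $P/pP$, we obtain
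\[
F\equiv p\,g(0)+F_z\cdot(z-\tilde z(0))\pmod{\fm'^2}.
\]
The $F_j$ are linearly independent in $\fm'/\fm'^2$, so the rows of $(g(0),F_z)$ are independent over $L$.
\end{proof}

\begin{lemma}\label{cost}
Let $\gamma$ be an arc on $Z$ over $B$ with $e=\ord_\gamma K_Z<\infty$. Suppose that its $N$-jet is defined over $B'$, where $N\ge1$.
\begin{enumerate}
\item The $(N+1)$-jet of $\gamma$ is defined after adjoining at most $n$ parameters.
\item If $N>e$, the $(N+e)$-jet of $x\gamma$ is defined after adjoining at most $ne-e$ parameters.
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{newton}), Lemma \ref{rank} and successive approximation, the $N$-jet of $\gamma$ extends to an arc $(f',\tilde z')$ over $B'$. Let $M$ be its matrix, and put $V'=B'[[t]]/(f')$ and $V'_B=B[[t]]/(f')$.

If $T$ is a $V'$-module of finite length $\ell$, any element of $T\otimes V'_B$ is defined after adjoining at most $\ell$ parameters. Indeed, one parameter defines its image in a simple quotient. We subtract a lift of this image and continue in the kernel.

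We can represent $\gamma$ by $(f'+t^Nb,\ \tilde z'+t^Nu)$. For $j\le N$, its $(N+j)$-jet depends only on the class of $(b,u)$ modulo $(f',t^j)$. By (\ref{newton}) this class is killed by $M$. For $j=1$ the kernel of $M$ has length $n$, which proves the first assertion.

For the second, write $u=(u_x,u_y)$. The $(N+e)$-jet of $x\gamma$ depends only on $(b,u_x)$ modulo $(f',t^e)$. The module $V'^r/F_yV'^r$ has length $e$, and the map
\[
(V'/t^e)^n\longrightarrow V'^r/F_yV'^r,\qquad(b,u_x)\longmapsto-bg+F_xu_x,
\]
is surjective because $M$ is. Its kernel $T$ has length $ne-e$, and our class lies in $T\otimes V'_B$.
\end{proof}

\subsection{Codimension}

Let $Z$ be regular. Formula (\ref{newton}) also holds over $W(R)$, with $R$ a perfect ring. It shows that the coefficient of $t^N$ in $F$ is an affine function of the coordinates of index $N$. The linear part depends only on the centre and has rank $r$. Where a fixed maximal minor is invertible, we can therefore solve for $r$ of these coordinates at every level. So, locally on $Z^0$,
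\begin{equation}\label{prod}
Z_N\simeq Z^0\times\A_k^{n(N-1)},
\end{equation}
compatibly with truncation, and up to perfection in case (M). Hence $nN-d_N(\gamma)$ is nonnegative and nondecreasing in $N$. Denote its limit by $c_Z(\gamma)$, and write $c$ for $c_\A$.

\begin{lemma}\label{cov}
If $\gamma\in Z_\infty$ is fat, then $c(x\gamma)=c_Z(\gamma)+\ord_\gamma K_Z$.
\end{lemma}

\begin{proof}
Put $e=\ord_\gamma K_Z$ and let $N>2e$. Lemma \ref{cost} gives $d_{N+e}(x\gamma)\le d_N(\gamma)+ne-e$. Hence $c(x\gamma)\ge c_Z(\gamma)+e$.

Conversely, let $L'$ be the algebraic closure of the field of coordinates of the $N$-jet of $x\gamma$. Extend this jet to an arc $(V',x')$ on $\A$ over $L'$, and let $V'_L$ be the induced disc over $L$. Lift the $y$-part of the $N$-jet of $\gamma$ to a tuple $y$ in $V'_L$. Then $F(x',y)\equiv0\pmod{t^N}$, so Hensel's lemma gives an exact solution $y'\equiv y\pmod{t^{N-e}}$. It has nonzero Jacobian, so it is algebraic over $\Frac V'$. By (\ref{alg}) it lies in $V'$.

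Write $y=y'+t^{N-e}u$. Then $F_y(x',y')u\equiv0\pmod{t^e}$, and the kernel of this matrix on $(V'/t^e)^r$ has length $e$. So $d_N(\gamma)\le d_N(x\gamma)+e$, which gives the opposite inequality.
\end{proof}

\section{Divisorial arcs, weights}

From now on $X$ is affine. We call $\gamma\in X_\infty$ \emph{stable} if it is fat and $c(x\gamma)<\infty$. A generization of a stable arc is stable.

Let $v=q\ord_E$ be centred in $X^0$, with $E\subset Z$. By the dimension formula $E$ is a $k$-variety of dimension $n-1$. Shrink $Z$ so that it is regular and $E$ is smooth. The $q$-jets on $Z$ which factor through $E$ are the ordinary jets of $E$ modulo $t^q$. (In case (M) we have $p=0$ on $E$, so $a_i=0$ for $i<q$.) They form an irreducible set of dimension $q(n-1)$. By (\ref{prod}), the arcs with contact at least $q$ along $E$ form an irreducible set. All its points satisfy $c_Z\ge q$, and its generic point satisfies $c_Z=q$. This generic point therefore has contact exactly $q$, and it is centred at the generic point of $E$.

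Let $\alpha_v$ be its image in $X_\infty$, and let $\bN_v$ be the closure of $\alpha_v$. The arc $\alpha_v$ is stable and $\ord_{\alpha_v}=v$. We write $\bN_E$ when $q=1$.

The next lemma is the classical argument of blowing up the centres of a valuation.

\begin{lemma}\label{model}
Let $V$ be a discrete valuation ring and let $\gamma:\Spec V\to X$ be dominant. One of the following holds.
\begin{enumerate}
\item $\gamma$ lifts to a regular $Z$ birational over $X$, with centre of codimension at most one.
\item $x\gamma$ lifts to regular schemes $Z_j$ birational over $\A$, with $\ord_{x\gamma}K_{Z_j}\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $Z_0=\A$. If the centre of $x\gamma$ on $Z_j$ has codimension at least two, shrink $Z_j$ so that the closure of the centre is regular, and let $Z_{j+1}$ be its blow-up. Then $Z_{j+1}$ is regular and $\ord_{x\gamma}K_{Z_{j+1}}>\ord_{x\gamma}K_{Z_j}$. If this never stops we are in the second case.

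Otherwise, normalize the last $Z_j$ in the function field of $X$. This is a finite operation because $\A$ is excellent. The map $\gamma$ lifts, with centre of codimension at most one. The local ring at the centre is the valuation ring of $\ord_\gamma$, so it contains $\cO(X)$. A small neighbourhood of the centre is the required $Z$.
\end{proof}

Let $\omega=h\,(dx)^{\otimes m}$ be a rational pluricanonical form, with $h\neq0$ and $m\ge1$. On a normal $Z$ birational over $X$ its divisor is $\dv_Z\omega=\dv h+mK_Z$. We call $\omega$ \emph{regular} if all these divisors are effective.

\begin{definition}
The \emph{weights} of a stable arc $\gamma$ and of a valuation $v=q\ord_E$ are
\[
\wt(\gamma)=c(x\gamma)+\frac1m\ord_\gamma h,\qquad
\wt(v)=q\Bigl(1+\frac1m\ord_E\omega\Bigr).
\]
\end{definition}

If $\gamma$ lifts to a regular $Z$ birational over $X$, Lemma \ref{cov} gives
\begin{equation}\label{wt}
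\wt(\gamma)=c_Z(\gamma)+\frac1m\ord_\gamma(\dv_Z\omega).
\end{equation}

\begin{lemma}\label{weight}
Let $\gamma$ be stable. Either $\ord_\gamma$ is trivial and $\wt(\gamma)\ge0$, or $\ord_\gamma$ is a divisorial valuation and $\wt(\gamma)\ge\wt(\ord_\gamma)$. Moreover $\wt(\alpha_v)=\wt(v)$.
\end{lemma}

\begin{proof}
The second case of Lemma \ref{model} is excluded by Lemma \ref{cov}, since $c(x\gamma)$ is finite. Apply (\ref{wt}) on the scheme $Z$ of the first case. If the centre is a divisor and the contact is $q$, then $c_Z(\gamma)\ge q$, with equality for $\alpha_v$.
\end{proof}

\section{Wedges}

Let $C\supset k$ be an algebraically closed field, complete for a nontrivial real valuation which is trivial on $k$. Let $\cO_C$, $\fm$ and $L$ be its valuation ring, maximal ideal and residue field. A \emph{wedge} is an arc $\Phi$ on $X$ over $\cO_C$. It induces a special arc $\alpha$ over $L$ and a generic arc $\beta$ over $C$.

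\begin{proposition}\label{key}
Let $\omega$ be regular and let $\Phi$ be a wedge with $\alpha$ stable. Suppose that $\rho\ge1$ functions on $\A_\infty$ take at $x\Phi$ nonzero values whose valuations are linearly independent over $\Q$. Then
\[
c(x\alpha)\ge c(x\beta)+\rho\qquad\text{and}\qquad\wt(\alpha)\ge\wt(\beta)+\rho.
\]
\end{proposition}

In case (M) we use two facts from \cite[Chapter 2]{FF}. The \emph{degree} of an element of $W(\cO_C)$ is the $p$-adic order of its image in $W(L)$.
\begin{itemize}
\item[(F1)] An element of finite positive degree is divisible by an element of degree one. An element of degree one is a unit times $p-[\varpi]$ for some $\varpi\in\fm$.
\item[(F2)] For $\varpi\in\fm$, the ring $\cO^\sharp=W(\cO_C)/(p-[\varpi])$ is the valuation ring of a complete algebraically closed field $C^\sharp$. Every element of $\cO^\sharp$ is the class of some $[b]$, and it then has absolute value $|b|$. If $\varpi=0$ then $C^\sharp=C$. Otherwise $C^\sharp$ has characteristic zero.
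\end{itemize}

\begin{proof}[Proof of Proposition \ref{key}]
We treat case (M) and list the simplifications for case (E) at the end. Let $S=W(\cO_C)[[t]]/(f)$ be the disc of $\Phi$, and let $V_\alpha$ be the disc of $\alpha$.

\medskip\noindent\emph{Step 1: the points of the wedge.}
For $\tau\in\fm$ put $t_\tau=t-[\tau]$. The ring $W(\cO_C)$ is $(p,[\tau])$-adically complete, so $W(\cO_C)[[t]]=W(\cO_C)[[t_\tau]]$. The element $f([\tau])$ has degree one, so it is a unit times some $\xi=p-[\varpi]$. Thus $S/t_\tau S$ is a ring $\cO^\sharp$ as in (F2). We call the prime ideal $t_\tau S$ a \emph{point} of the wedge.

We claim that if the image of $G\in S$ in $V_\alpha$ has finite order $d$, then
\begin{equation}\label{fact}
G=\text{unit}\cdot t_{\tau_1}\cdots t_{\tau_d}\qquad\text{for some }\tau_1,\dots,\tau_d\in\fm.
\end{equation}
If $d=0$, then $G$ is a unit modulo $t$, hence a unit. By induction it is enough to find one factor when $d>0$.

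As $\alpha$ is fat, $p\ne0$ in $V_\alpha$, so some $a_i$ is a unit. By Weierstrass preparation, $S$ is the quotient of $W(\cO_C)[t]$ by a distinguished polynomial. The norm of $G$ from $S$ to $W(\cO_C)$ has degree $d$, so by (F1) it is divisible by an element $\xi$ of degree one. Put $\cO^\sharp=W(\cO_C)/\xi$. Since $C^\sharp$ is algebraically closed, there is a $W(\cO_C)$-homomorphism $S\to\cO^\sharp$ which kills $G$. It sends $t$ into the maximal ideal, hence to the class of some $[\tau]$ with $\tau\in\fm$. Then $\xi$ divides $f([\tau])$, and both have degree one, so they generate the same ideal. The kernel of $S\to\cO^\sharp$ is therefore $t_\tau S$. This proves (\ref{fact}).

Given a point $t_\tau S$, let $B$ be the $\xi$-adic completion of $W(\cO_C)_{(\xi)}$. It is a complete discrete valuation ring with uniformizer $\xi$ and residue field $C^\sharp$, and it equals $W(C)$ when $\varpi=0$. The ring
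\[
V_\tau=B[[t_\tau]]/(f)
\]
is a discrete valuation ring with uniformizer $t_\tau$ and residue field $C^\sharp$. The map $S\to V_\tau$ gives $\gamma_\tau:\Spec V_\tau\to X$. We have $\gamma_0=\beta$.

An element $t_{\tau'}$ lying in $t_\tau S$ generates this ideal, as we see by comparing orders in $V_\alpha$. So $t_{\tau'}$ has order one in $V_\tau$ if it defines the same point, and order zero otherwise. By (\ref{fact}) every $\gamma_\tau$ is dominant, and the order of a function along $\alpha$ is the sum of its orders at all points.

Write $h=h_1/h_2$ with $h_1,h_2\in\cO(X)$. Put $\tau_0=0$, and let $\tau_1,\dots,\tau_s$ represent the other points at which $h_1h_2$ vanishes, each taken once. Then
\begin{equation}\label{sum}
\ord_\alpha h=\ord_\beta h+\sum_{i=1}^s\ord_{\gamma_{\tau_i}}h.
\end{equation}
For $i\ge1$, Lemma \ref{model} lifts $x\gamma_{\tau_i}$ to a regular scheme $Z_i$, with centre of positive codimension, in such a way that the order $e_i$ of $K_{Z_i}$ along the lift satisfies
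\begin{equation}\label{pos}
e_i+\frac1m\ord_{\gamma_{\tau_i}}h\ge0.
\end{equation}
In the first case of that lemma, (\ref{pos}) holds because $\omega$ is regular. In the second case $e_i$ can be taken as large as we wish.

\medskip\noindent\emph{Step 2: parameters at one point.}
Call a subfield $C'\subset C$ \emph{closed} if it contains $k$ and is complete, algebraically closed and nontrivially valued. To adjoin a parameter to $C'$ is to take the smallest closed subfield containing $C'$ and one more element of $C$.

Fix a point, with its $\tau$ and $\varpi$. If $C'$ contains $\tau$ and $\varpi$, the constructions above give $C'^\sharp\subset C^\sharp$ and $B'\subset B$. By (F2), any given element of $C^\sharp$ lies in $C'^\sharp$ after adjoining one parameter. So the rings $B'$ form a family as in Section \ref{lin}.

\emph{Let $i\ge1$ and $N>2e_i$. After adjoining at most $nN-e_i$ parameters to any closed subfield, it contains $\tau_i$ and the corresponding $\varpi$, and the $N$-jet of $x\gamma_{\tau_i}$ is defined over $B'$.}

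To prove this, let $\zeta\in Z_i$ be the centre. Let $R_0$ be the image of $\Lambda[[x_1,\dots,x_l]]$ in the residue field $\kappa(\zeta)\subset C^\sharp$. Put $n_0=\dim R_0$, and let $n_1$ be the transcendence degree of $\kappa(\zeta)$ over $R_0$. The dimension formula gives
\[
n_0+n_1=n-\operatorname{codim}\zeta\le n-1.
\]
The map $R_0\to\cO^\sharp$ is local, hence continuous. If $\varpi=0$, then $R_0$ is finite over a power series ring in $n_0$ variables over $k$. If $\varpi\ne0$, it is finite over a power series ring in $n_0-1$ variables over $\Lambda$. In either case $n_0$ parameters suffice to obtain $\varpi\in C'$ and $R_0\subset C'^\sharp$, because $C'^\sharp$ is complete and algebraically closed. With $n_1$ more we have $\kappa(\zeta)\subset C'^\sharp$, and with one more we have $\tau_i\in C'$. So far at most $n$ parameters have been used.

Present $Z_i$ near $\zeta$ as in Section \ref{lin}. Define $\sigma:P\to B'$ by lifting the values of the variables at $\zeta$, using Teichm\"uller elements of $W(\cO_{C'})$ for $x_1,\dots,x_l$. These are topologically nilpotent, so $\sigma$ is defined on power series. Taylor's formula in $W(\cO_C)[[t]]$, modulo each power of $(\xi,t_{\tau_i})$, shows that the map $P\to V_{\tau_i}$ is given by (\ref{tay}). After multiplying $f$ by a unit, our lift is therefore an arc over $B$ in the variable $t_{\tau_i}$. Its $1$-jet is defined over $B'$.

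By the first part of Lemma \ref{cost}, its $(N-e_i)$-jet needs at most $n(N-e_i)$ parameters in all. By the second part, $ne_i-e_i$ more define the $N$-jet of $x\gamma_{\tau_i}$. This proves the assertion.

\medskip\noindent\emph{Step 3: interpolation.}
Suppose that $C'$ is closed, that it contains $\tau_0,\dots,\tau_s$ and the corresponding elements $\varpi$, and that the $N$-jets of $x\gamma_{\tau_0},\dots,x\gamma_{\tau_s}$ are defined over the corresponding rings $B'$. We show that \emph{the $(s+1)N$-jet of $x\alpha$ is defined over the residue field $L'$ of $C'$.}

Let $Q$ run through a chain of partial products of $\prod_{i=0}^st_{\tau_i}^N$, starting with $Q=t$ and adding one factor at a time. We construct $f'$ and $x'$ over $W(\cO_{C'})[[t]]$ such that
\begin{equation}\label{int}
f'\equiv p\pmod t,\qquad\text{and}\qquad f'\equiv0,\quad x'\equiv x\quad\text{in }S/QS.
\end{equation}
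For $Q=t$ take $f'=p$ and $x'=[x(0)]$.

Suppose that (\ref{int}) holds, and let $t_\tau$ be the next factor. Write $f'=Qb$ in $S$. We have $Q=t_\tau^\nu Q_1$ with $\nu<N$ and $Q_1$ a unit in $V_\tau$. By hypothesis $V_\tau/t_\tau^N$ contains a subring $V'/t_\tau^N$, where $V'$ is a discrete valuation ring which is a quotient of $B'[[t_\tau]]$, with uniformizer $t_\tau$ and residue field $C'^\sharp$. This subring contains the images of $f'$ and of $Q_1^{\pm1}$, hence that of $t_\tau^\nu b$. So the class of $b$ in $S/t_\tau S=\cO^\sharp$ lies in $C'^\sharp\cap\cO^\sharp$, which is the valuation ring of $C'^\sharp$. Lift this class to $b'\in W(\cO_{C'})$ and replace $f'$ by $f'-Qb'$. The same subring contains the image of $x-x'$, so we can correct $x'$ in the same way. Now (\ref{int}) holds for $Qt_\tau$.

At the end $f'=uf+Qu'$ for some series $u,u'$. Setting $t=0$ shows that $u$ is a unit, so $(f',Q)=(f,Q)$. Reduce to $W(L)[[t]]$. Then $Q$ becomes $t^{(s+1)N}$, and the reduction of $(f',x')$ has coefficients in $W(L')$ and represents the jet of $x\alpha$.

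\medskip\noindent\emph{Step 4: counting.}
Take $N$ large. Start with the smallest closed subfield containing the coordinates of the $N$-jet of $x\beta$. It contains the $\rho$ values in the statement. Apply Step 2 at $\tau_1,\dots,\tau_s$. The resulting field $C'$ is the completed algebraic closure of a field of transcendence degree at most $d_N(x\beta)+\sum_{i\ge1}(nN-e_i)$ over $k$.

Completion and algebraic closure change neither the rational rank of the value group nor the transcendence degree of the residue field. Abhyankar's inequality and Step 3 give
\[
d_{(s+1)N}(x\alpha)+\rho\le\operatorname{tr.deg}_kL'+\rho\le d_N(x\beta)+\sum_{i=1}^s(nN-e_i).
\]
For large $N$ this reads
\[
c(x\alpha)\ge c(x\beta)+\rho+\sum_{i=1}^se_i.
\]
The first assertion follows since $e_i\ge0$. The second follows from (\ref{sum}) and (\ref{pos}).

\medskip
In case (E) we have $S=\cO_C[[t]]$, $t_\tau=t-\tau$, $B=C^\sharp=C$ and $V_\tau=C[[t_\tau]]$. Formula (\ref{fact}) is Weierstrass preparation. In Step 2 the field $\kappa(\zeta)$ has transcendence degree at most $n-1$ over $k$, so $\tau_i$ and the centre again need at most $n$ parameters. In Step 3 only $x'$ has to be constructed, which is Hermite interpolation. The rest is unchanged.
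\end{proof}

\begin{corollary}\label{drop}
Let $\omega$ be regular and let $\alpha$ be stable. Every generization $\beta\ne\alpha$ of $\alpha$ satisfies $\wt(\alpha)\ge\wt(\beta)+1$.
\end{corollary}

\begin{proof}
The ring of $\A_\infty$ is a polynomial ring in countably many variables, or its perfection. Since $c(x\alpha)$ is finite, the prime $\fp$ of $x\alpha$ comes from a finite level. So it is the radical of an ideal $(g_1,\dots,g_j)$. By (\ref{fib}) the $g_i$ do not all vanish at $\beta$.

Choose a valuation ring $U$ of the residue field of $\beta$ which dominates the local ring of $\overline{\{\beta\}}$ at $\alpha$. Let $g$ be one of the $g_i$ of least value. Localize $U$ at the prime $\sqrt{gU}$ and divide by $\bigcap_ig^iU$. We get a valuation ring of rank one in which $g$ is neither zero nor a unit. Its closed point maps to a generization of $\alpha$ at which all the $g_i$ vanish, hence to $\alpha$ by (\ref{fib}). Its generic point maps to a specialization $\beta'$ of $\beta$.

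Passing to a completed algebraic closure gives a wedge with special arc $\alpha$ and generic arc $\beta'$. Proposition \ref{key} with $\rho=1$ yields $\wt(\alpha)\ge\wt(\beta')+1$ and $c(x\beta')<c(x\alpha)$. If $\beta'\ne\beta$, we conclude by induction on $c(x\alpha)$.
\end{proof}

\section{The numerical criterion, codimension}

\begin{proof}[Proof of Theorem \ref{T2}]
Since $X$ is affine and $\pi$ is birational, every line bundle on $Y$ has a nonzero section. So there is an effective Cartier divisor $D$ with $-D$ ample. Suppose that $K_Y-\Delta$ is nef over $X$, and let $\delta>0$ be rational. Then $K_Y-\Delta-\delta D$ is ample. For $m$ sufficiently divisible there is an effective Cartier divisor $G\sim m(K_Y-\Delta-\delta D)$ which does not contain the centre of $v$. Thus there is a form $\omega$ with
\[
\dv_Y\omega=G+m\Delta+m\delta D.
\]
It is regular because $Y$ is canonical. Every divisorial valuation $v''$ over $X$ satisfies $\wt(v'')=\ld_Y(v'')+\frac1mv''(\dv_Y\omega)$. Therefore
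\begin{equation}\label{two}
\wt(v)=\ld_Y(v)+v(\Delta)+\delta v(D),\qquad
\wt(v'')\ge\ld_Y(v'')+v''(\Delta)\ge1.
\end{equation}

\emph{Part 1.} The arc $\alpha_{v'}$ is a generization of $\alpha_v$, different from it. Corollary \ref{drop} and Lemma \ref{weight} give $\wt(v)\ge\wt(v')+1$. Use (\ref{two}) and let $\delta\to0$.

\emph{Part 2.} Take $\Delta=0$. Every stable arc in $\cH$ has weight at least $\varepsilon$, by Lemma \ref{weight} and (\ref{two}). By Corollary \ref{drop}, a chain of generizations of $\alpha_v$ in $\cH$ has length at most $\ld_Y(v)+\delta v(D)-\varepsilon$. Letting $\delta\to0$ gives the bound.

Now suppose that the centre of $v$ is a regular point of $Y$ on a component $\Gamma$ of $\pi^{-1}(\Sigma)$ of codimension $\varepsilon$. Let $\tilde\alpha$ be the lift of $\alpha_v$. By (\ref{wt}), $c_Y(\tilde\alpha)=\ld_Y(v)$. Over a regular neighbourhood of the centre, the $N$-jets centred on $\Gamma$ form an irreducible set of dimension $nN-\varepsilon$, by (\ref{prod}). For large $N$ the jet of $\tilde\alpha$ has codimension $\ld_Y(v)-\varepsilon$ in this set. By (\ref{prod}) again, $\tilde\alpha$ has a chain of generizations of this length, all centred on $\Gamma$. They are fat, and $Y_\infty\to X_\infty$ is injective on fat arcs. Their images form a chain of the same length in $\cH$.

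\emph{Part 3.} The local ring of $X_\infty$ at $\alpha_v$ has finite embedding dimension, so its completion $\hat\cO$ is Noetherian \cite{R,dFD2}. Let $\fp$ be the prime of $x\alpha_v$. By (\ref{fib}), it generates an ideal of $\hat\cO$ which is primary to the maximal ideal.

Let $d=\dim\hat\cO$. For the upper bound we may assume $d\ge1$. Let $R$ be an integral quotient of $\hat\cO$ of dimension $d$. By prime avoidance, $R$ has a system of parameters $g_1,\dots,g_d$ coming from $\fp$. It is finite over $L_0[[g_1,\dots,g_d]]$, where $L_0\supset k$ is a coefficient field. Give the $g_i$ positive real values which are linearly independent over $\Q$, and extend this monomial valuation to $\Frac R$. We obtain a wedge with special arc $\alpha_v$, to which Proposition \ref{key} applies with $\rho=d$. Hence $d\le\wt(v)$, and $\delta\to0$ gives $d\le\ld_Y(v)$.

If $Y$ is regular at the centre, then by (\ref{prod}) the completed local ring of $Y_\infty$ at $\tilde\alpha$ is regular of dimension $c_Y(\tilde\alpha)=\ld_Y(v)$. In it too, $\fp$ generates an ideal primary to the maximal ideal. So the local homomorphism from $\hat\cO$ to this ring has zero-dimensional closed fibre, and $d\ge\ld_Y(v)$.
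\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
In mixed characteristic, Cohen's theorem makes the local ring finite over $W(k)[[x_1]]$. We are then in case (M), with $X^0=\{O\}$. In equal characteristic the singularity is isolated, so by \cite[Theorem 3.8]{Ar} the ring is the completion of a local ring of an affine surface over $k$. We may assume that this surface is normal, with $O$ as its only singular point. Replacing $X$ by it changes neither the arcs through $O$ nor the divisors over $O$, and puts us in case (E).

The minimal resolution exists and is projective over $X$ \cite{Li}. It is canonical because it is regular. Adjunction and minimality give $K_{\tilde X}\cdot E_i\ge0$. Parts 1 and 3 now follow from Theorem \ref{T2} with $Y=\tilde X$ and $\Sigma=\{O\}$.

An arc through $O$ whose generic point does not map to $O$ lifts to $\tilde X$ by properness. The constant arc lifts to any closed point of the exceptional set. By (\ref{prod}), the arcs centred on $E_i$ form an irreducible set, and its generic point maps to $\alpha_{\ord_{E_i}}$. Hence $\cH=\bigcup_i\bN_{E_i}$. Part 1 with $\Delta=0$ shows that none of these sets contains another.
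\end{proof}

\begin{remark}\label{perf}
The Nash map is also bijective for any singular excellent normal local ring of dimension two with perfect residue field $k_0$. The space $\cH$ is defined in the same way over $k_0$, using the completion. The completed strict henselization is normal, and its space of arcs is $\cH\times_{k_0}\bar k_0$. Its minimal resolution is obtained by base change, since regularity and the nefness of the canonical divisor are preserved. The components of $\cH$ and the exceptional curves over $k_0$ are the Galois orbits of those over $\bar k_0$, so Theorem \ref{T1} applies. We do not treat imperfect residue fields.
\end{remark}

\section{Examples}

\begin{example}
The ring $W(k)[[y,z]]/(p^2+y^3+z^5)$ is a rational double point of type $E_8$ which contains no field. For its intersection matrix, (\ref{mor}) has no solution for many pairs $(i,j)$; see the table in \cite{Mo}. By Theorem \ref{T1} its space of arcs has exactly eight components, for every prime $p$. The set $\bN_{q\ord_{E_i}}$ has codimension $q-1$.
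\end{example}

The second example proves Theorem \ref{T3}.

\begin{example}
Let $k$ have characteristic $p>0$ and let $X=\Spec k[x,y]$. For $j\ge1$, let $T_j$ be the toric divisor along which $x$ and $y$ have orders $j$ and $j+1$. It is the curve $u=0$ in the chart
\[
x=\theta u^j,\quad y=\theta u^{j+1},\qquad\text{where }u=y/x,\quad\theta=x^{j+1}/y^j\ne0.
\]
Define two kinds of divisors by further charts with coordinates $(u,\eta)$:
\begin{itemize}
\item $E'$ is the curve $u=0$ for $j=p$ and $\theta=1+\eta u^{p+2}$;
\item $E_\mu$ is the curve $u=0$ for $j=2p$ and $\theta=1+\mu u+\eta u^2$.
\end{itemize}
To obtain $E_\mu$, we blow up the point $\theta=1$ of $T_{2p}$, and then the point $\mu$ of the new curve. This last point lies on no other exceptional curve. The blow-ups needed for $E'$ do not involve the new curve. So all pairs $(E_\mu,E')$ have the same combinatorial type, and in particular the same intersection matrix.

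Along the generic arcs of $E'$ and of $E_\mu$ we have $u=u_1t+\cdots$ with $u_1\ne0$. For $E'$ we get $x\equiv u^p\pmod{t^{2p+2}}$. Hence the coefficient of $t^{2p+1}$ in $x$ vanishes on $\bN_{E'}$. For $E_\mu$, since $3p\ge2p+2$, we get
\[
x\equiv u_1^{2p}t^{2p}+\mu u_1^{2p+1}t^{2p+1}\pmod{t^{2p+2}},\qquad\ord_ty=2p+1.
\]
Therefore $\bN_{E_\mu}\not\subset\bN_{E'}$ when $\mu\ne0$.

Now let $(x,y)$ be the generic arc of $E_0$. Put $z=st+u_1^2t^2$ and
\[
x_s=x+s^pt^p,\qquad y_s=y+s^{p+1}t^{p+1}+s^pu_1^2t^{p+2}.
\]
Then $x_s\equiv z^p\pmod{t^{2p+2}}$ and $y_s\equiv z^{p+1}\pmod{t^{p+3}}$. For $s\ne0$ this means
\[
x_s=z^p\bigl(1+O(t^{p+2})\bigr),\qquad y_s=z^{p+1}\bigl(1+O(t^2)\bigr).
\]
So $y_s/x_s$ has order one. Since $(1+O(t^2))^p=1+O(t^{2p})$ and $2p\ge p+2$, we also have
\[
x_s^{p+1}/y_s^p\equiv1\pmod{t^{p+2}}.
\]
Thus for $s\ne0$ the arc $(x_s,y_s)$ lifts to an arc centred on $E'$. Letting $s$ specialize to $0$ gives $\bN_{E_0}\subset\bN_{E'}$.
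\end{example}

\end{document}
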